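\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\I}{\mathcal I}
\newcommand{\Out}{\mathcal O_s}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Steady flows with bounded outflow]{On steady Navier--Stokes flows with bounded outflow: critical decay, isolated singularities and Landau rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
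(A) It is not known whether large steady Navier--Stokes flows in a three-dimensional exterior domain obey the scale-invariant bound $|u|\le C/|x|$. We show that this bound follows from the one-sided condition
\[
x\cdot u(x)\le M ,
\]
where $M$ is an arbitrary constant. Nothing beyond algebraic decay on average is assumed about the inflow or the tangential velocity, and the Dirichlet integral need not be finite. The same implication holds at an isolated singularity of any finite order that is not a sink. The proof has three main parts.
\begin{itemize}
\item[(1)] A two-level truncation of the head pressure gives an energy estimate in which the inflow enters only through its total volume flux.
\item[(2)] This estimate yields a reverse Hardy inequality, and hence compactness of rescaled solutions.
\item[(3)] A steady $H^1$ Euler flow that is tangent to concentric spheres and decays at infinity is shown to vanish.
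\end{itemize}

(B) As an application, we prove \v Sver\'ak's conjecture on the rigidity of Landau solutions when $M$ is below an absolute constant, without any symmetry or any restriction on the size of $|x||u|$. The conjecture for large $M$ is not settled here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and related works}
This paper concerns the behavior, near infinity or near an isolated singular point, of solutions of the steady Navier--Stokes equations in three dimensions:
\begin{equation}\label{NS}
-\Delta u+u\cdot\na u+\na p=0,\qquad \dv u=0 .
\end{equation}
The system is invariant under $u\mapsto\lambda u(\lambda\,\cdot)$, $p\mapsto\lambda^2p(\lambda\,\cdot)$, and the pointwise bound compatible with this scaling is
\begin{equation}\label{crit}
|u(x)|\le \frac{C}{|x|}.
\end{equation}
It is attained by the Landau solutions \cite{Lan}. In spherical coordinates $(\rho,\phi,\theta)$ about a suitable axis, these are
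\begin{equation}\label{Landau}
U=\frac2\rho\Big(\frac{a^2-1}{(a-\cos\phi)^2}-1\Big)e_\rho-\frac{2\sin\phi}{\rho\,(a-\cos\phi)}\,e_\phi,\qquad 1<a\le\infty .
\end{equation}
For a solution of \eqref{NS} in a spherical shell, the net volume flux and the force
\[
m=\int_{S_R}u\cdot e_\rho\dd S,\qquad
b=\int_{S_R}\big(u\otimes u+pI-\na u-\na u^{\top}\big)e_\rho\dd S
\]
do not depend on the sphere $S_R=\{|x|=R\}$. For each $b\in\R^3$ there is exactly one Landau solution $U^b$ with force $b$, and $U^0=0$.

Two open problems are attached to \eqref{crit}. The first is to decide when it holds. Leray \cite{Ler} constructed exterior solutions with finite Dirichlet integral for data of any size, while Finn \cite{Fin} constructed solutions satisfying \eqref{crit} for small data. Whether a large Leray solution that is at rest at infinity satisfies \eqref{crit}, or even the energy equality, is unknown; see \cite[Chapter X]{Gal}.

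The second problem is the conjecture of \v Sver\'ak \cite{Sve} that every solution in $\R^3\setminus\{0\}$ satisfying \eqref{crit} is a Landau solution. He proved this for $(-1)$-homogeneous solutions. Miura and Tsai \cite{MT} proved it when the constant in \eqref{crit} is small, and Korolev and \v Sver\'ak \cite{KS} obtained the corresponding asymptotics in exterior domains. Kwon and Tsai \cite{KT} studied bifurcation from the Landau family. Recently Shi and Zhang \cite{SZ} treated rotated and discretely self-similar solutions, for ranges of the similarity parameters that depend on the constant in \eqref{crit}. In dimensions $n\ge4$ the analogous problem was solved in \cite{BGLWX}.

The energy flux through a sphere carries a factor $u\cdot e_\rho$, so it is natural to look for conditions on this component alone. Vergara-Hermosilla \cite{VH} used this to show that an $\dot H^1(\R^3)$ solution vanishes if $u\cdot e_\rho\in L^r(\R^3)$ for some $3/2<r\le3$. Chae and Wolf \cite{CW} used the corresponding fact for planes in the evolutionary problem. These conditions are two-sided, and they make the flux small at the relevant scales.

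Our condition is one-sided and involves no smallness. Fix $1<s<\infty$ and define the \emph{outflow} at scale $R$ by
\begin{equation}\label{out}
\Out(R)=\Big(\frac1{R^3}\int_{R<|x|<2R}(x\cdot u)_+^s\dd x\Big)^{1/s}.
\end{equation}
This quantity is scale invariant, and it is bounded whenever $x\cdot u$ is bounded from above. We now state the main results.

\begin{thm}\label{Thm1}
Let $(u,p)$ be a smooth solution of \eqref{NS} in $\{|x|\ge1\}$ such that
\begin{equation}\label{Hinf}
(u,p)(x)\to0\ \text{ as }|x|\to\infty,\qquad u\in L^q(\{|x|>1\})\ \text{ for some }q<\infty .
\end{equation}
Then $u$ satisfies \eqref{crit} if and only if $\sup_{R\ge1}\Out(R)<\infty$.
\end{thm}

\begin{thm}\label{Thm2}
Let $(u,p)$ be a smooth solution of \eqref{NS} in $\{0<|x|\le1\}$ such that
\begin{equation}\label{H0}
u(x)=O(|x|^{-N})\ \text{ as }x\to0\ \text{ for some }N<\infty,\qquad m\ge0 .
\end{equation}
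Then $u$ satisfies \eqref{crit} if and only if $\sup_{R\le1/2}\Out(R)<\infty$.
\end{thm}

\begin{rem}
A solution with finite Dirichlet integral and zero limit at infinity satisfies \eqref{Hinf} with $q=6$, after a constant is subtracted from $p$; see \cite[Section X.5]{Gal}. Thus Theorem \ref{Thm1} applies to Leray solutions with data of any size. If such a solution decays more slowly than $1/|x|$, it must contain outgoing streams with unbounded local Reynolds number $x\cdot u$. Large inflow and large tangential velocity cannot by themselves produce slow decay.
\end{rem}

Next we turn to \v Sver\'ak's conjecture. A solution in $\R^3\setminus\{0\}$ that satisfies \eqref{crit} also satisfies \eqref{H0}, and it satisfies \eqref{Hinf} once $p$ is normalized. Hence the following theorem covers all the solutions in the conjecture.

\begin{thm}\label{Thm3}
Let $(u,p)$ be a smooth solution of \eqref{NS} in $\R^3\setminus\{0\}$ satisfying \eqref{Hinf} and \eqref{H0}. Suppose that $\Out(R)\le M$ for all $R>0$.
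\begin{itemize}
\item[(i)] We have $|u(x)|\le K/|x|$, where $K$ depends only on $M$ and $s$.
\item[(ii)] There is $\varepsilon>0$, depending only on $s$, such that $u$ is a Landau solution if $M\le\varepsilon$.
\end{itemize}
In particular, there is an absolute constant $\varepsilon_0>0$ such that $u$ is a Landau solution whenever $x\cdot u\le\varepsilon_0$ everywhere.
\end{thm}

\begin{rem}
The hypotheses are needed in the following sense. The Landau solutions \eqref{Landau} satisfy $x\cdot U>-2$ and have zero net flux, so their outflow is uniformly bounded in the $L^1$ sense. On the other hand $\sup|x||U|\to\infty$ as $a\downarrow1$. Therefore part (i) of Theorem \ref{Thm3} is false if outflow is replaced by inflow, and it is false for $s=1$. The sink $u=-x/|x|^3$ shows that the condition $m\ge0$ cannot be dropped. The rigid rotation $u=e_3\times x$ shows that some assumption at infinity is necessary.
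\end{rem}

\begin{rem}
We do not prove \v Sver\'ak's conjecture in full. For large $M$, Theorem \ref{Thm3} bounds the solution but does not identify it. Nor do we prove that the outflow of every Leray solution is bounded.
\end{rem}

The theorems have the following consequences.

\begin{cor}\label{Cor}
Let $\varepsilon$ be the constant in Theorem \ref{Thm3}.
\begin{itemize}
\item[(i)] Under \eqref{Hinf}, if the outflow is bounded for $R\ge1$, then the energy equality holds:
\[
\int_{|x|>1}|\na u|^2\dd x=\int_{S_1}\Big[\big(p+\tfrac12|u|^2\big)u\cdot e_\rho-u\cdot\p_\rho u\Big]\dd S .
\]
If moreover $(u,p)$ is a smooth solution in all of $\R^3$, then $u\equiv0$.
\item[(ii)] Under \eqref{Hinf}, if $\limsup_{R\to\infty}\Out(R)\le\varepsilon$, then $u=U^b+o(|x|^{-1})$ as $|x|\to\infty$.
\item[(iii)] Under \eqref{H0}, if $\limsup_{R\to0}\Out(R)\le\varepsilon$, then $u=U^b+o(|x|^{-1})$ as $x\to0$. If also $b=0$, the singularity is removable.
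\end{itemize}
\end{cor}

\subsection{Difficulties and strategies}
Write $u_\rho=u\cdot e_\rho$ and $\omega=\curl u$, and let $\Phi=p+\frac12|u|^2$ be the head pressure. The dissipation in a shell is controlled by the flux of $\Phi u$ through its boundary. An upper bound on $u_\rho$ controls the inflow only in $L^1$, through conservation of mass. The inflow may therefore concentrate where $|\Phi|$ is large, for instance in a thin vortex core. Its contribution to the flux is then at least comparable with the dissipation, and it cannot be absorbed when $M$ is large.

To get around this, we use the identity
\begin{equation}\label{head}
\mathcal L\Phi=-|\omega|^2,\qquad \mathcal L=-\Delta+u\cdot\na ,
\end{equation}
whose maximum principle has been a basic tool since Gilbarg and Weinberger \cite{GW}. At the outer boundary of the shell, the positive part of $\Phi$ has a favorable flux and can be discarded. At the inner boundary, we cut $\Phi$ off from below at a level $-T$, where $T$ bounds the pressure on one intermediate sphere. The div--curl estimate of \cite{CLMS} shows that $T$ can be taken comparable with the local Dirichlet integral. After these two truncations, the inflow appears only in the product of $T$ with the volume flux through the inner sphere. This flux is $O(\delta)$ on a sphere of radius $\delta$, so the product can be absorbed for every $M$.

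The result is a reverse Hardy inequality, which bounds the Dirichlet integral on each dyadic annulus by $L^2$ norms of the velocity. If \eqref{crit} failed, we could then normalize the solution at scales of nearly maximal growth, as with P\'olya peaks in function theory, and obtain a nonzero steady Euler flow $(v,q)$ in $H^1_{\rm loc}(\R^3\setminus\{0\})$ with $x\cdot v=0$.

It remains to exclude such flows. Homogeneous tangential Euler flows were studied by Shvydkoy \cite{Shv}, but our limit need not be homogeneous or smooth. Its pressure satisfies $\rho\,\p_\rho q=|v|^2$. On the other hand, the curvature of the sphere forces $v$ to vanish wherever $q$ attains its minimum on a sphere. Hence this minimum does not depend on the radius, which is incompatible with decay at infinity. To justify the argument at $H^1$ regularity, we first prove that the velocity is continuous on almost every sphere. The idea of controlling the speed by the pressure along streamlines comes from the planar theory of Amick \cite{Ami} and Korobkov, Pileckas and Russo \cite{KPR}.

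The paper is arranged as follows. Section \ref{Sec2} fixes the setting, and Section \ref{Sec3} contains the pressure estimates. The one-sided energy estimate and the reverse Hardy inequality are proved in Sections \ref{Sec4} and \ref{Sec5}. Section \ref{Sec6} treats tangential Euler flows. Theorems \ref{Thm1} and \ref{Thm2} are proved in Section \ref{Sec7}, Theorem \ref{Thm3} in Section \ref{Sec8}, and Corollary \ref{Cor} in Section \ref{Sec9}.

\section{Setup on dyadic annuli}\label{Sec2}

We use the following standard form of interior regularity. It is obtained by iterating the interior Stokes estimate of \cite{ST}, which needs no bound on the pressure.
\begin{itemize}
\item[(R)] If a solution of \eqref{NS} in a ball of radius $2$ has $L^\infty$ norm or $H^1$ norm at most $K$, then on the concentric ball of radius $1$ all derivatives of $u$ and of $\na p$ are bounded in terms of $K$ and their order.
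\end{itemize}
In particular, \eqref{crit} implies $|\na u|\le C|x|^{-2}$ and $|\na p|\le C|x|^{-3}$.

We treat three cases together. In each of them we assume that $\Out(R)\le M$ whenever $\{R<|x|<2R\}\subset\Omega$.
\begin{itemize}
\item[(E)] $\Omega=\{|x|\ge1\}$ and \eqref{Hinf} holds.
\item[(I)] $\Omega=\{0<|x|\le1\}$ and \eqref{H0} holds. We subtract a constant from $p$ so that $\Phi<0$ on $S_1$.
\item[(W)] $\Omega=\R^3\setminus\{0\}$ and \eqref{crit} holds with some constant. We normalize $p$ to vanish at infinity.
\end{itemize}
In cases (I) and (W) we have $m=0$. Indeed, $m\le CMR$ for every small $R$, by averaging over the spheres in $\{R<|x|<2R\}$; in case (I) we also have $m\ge0$, and in case (W) we have $|m|\le CR$. In all three cases,
\begin{equation}\label{end}
\text{for each $c>0$, we have $\Phi<c$ near the outer end of $\Omega$,}
\end{equation}
where the outer end is $S_1$ in case (I) and infinity otherwise.

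Let $A=\{1<|x|<2\}$ and $\I=\{j\in\Z:2^jA\subset\Omega\}$. For $j\in\I$ put
\[
u^j(x)=2^ju(2^jx),\qquad p^j(x)=4^jp(2^jx),\qquad
a_j=\int_A|u^j|^2,\qquad e_j=\int_A|\na u^j|^2 .
\]
For $j\notin\I$ put $a_j=e_j=0$. If $j+k\in\I$, then
\begin{equation}\label{scale}
\int_{2^kA}|u^j|^2=2^ka_{j+k},\qquad \int_{2^kA}|\na u^j|^2=2^{-k}e_{j+k}.
\end{equation}

\begin{lemma}\label{Lgrowth}
There are $\Lambda\in(1,4)$ and $L\ge4$ such that
\[
\sup_{j\ge0}\Lambda^{-j}a_j<\infty,\qquad \sup_{j\in\Z}L^{-|j|}(a_j+e_j)<\infty .
\]
In case \textup{(W)} one can take $\Lambda=2$ and $L=4$.
\end{lemma}

\begin{proof}
In case (E), $u$ is bounded, so we may assume $q>3$. H\"older's inequality gives $a_j\le C2^{(2-6/q)j}$. By (R), $\na u$ is bounded, so $e_j\le C16^j$. In case (I), we may assume $N\ge1$. Applying (R) on balls of radius comparable to $|x|^N$ gives $|\na u|\le C|x|^{-2N}$, so we can take $\Lambda=2$ and $L=16^N$. In case (W), both sequences are bounded.
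\end{proof}

Define
\[
w(k)=\begin{cases}\Lambda^k,&k\ge0,\\ L^{|k|},&k<0,\end{cases}\qquad
\alpha_j=\sup_{k\in\Z}\frac{a_{j+k}}{w(k)},\qquad
E_j=\sup_{k\in\Z}\frac{e_{j+k}}{L^{|k|}} .
\]
Both suprema are finite by Lemma \ref{Lgrowth}. Since $w(k+l)\le w(k)w(l)$,
\begin{equation}\label{slow}
\alpha_{j+k}\le w(k)\alpha_j\le L^{|k|}\alpha_j,\qquad E_{j+k}\le L^{|k|}E_j .
\end{equation}

In Sections \ref{Sec3}--\ref{Sec5} and \ref{Sec7}, $C$ denotes constants that depend only on $M,s,L,\Lambda$ and on any parameters shown as subscripts. The letter $C_0$ denotes constants that may depend on the solution but not on $j$. \emph{In case \textup{(W)} we can always take $C_0=0$.}

\section{Estimates of the pressure}\label{Sec3}

Fix a radial function $\zeta\in C_c^\infty(A)$ with $\int\zeta=1$. The first lemma includes the Euler equations.

\begin{lemma}\label{Lpress}
Let $G\Subset G'$ be open annuli centered at the origin, with $A\subset G$, and let $0\le\kappa\le1$. Suppose that $(u,p)\in H^1(G')\times L^{3/2}(G')$ solves
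\[
-\kappa\Delta u+u\cdot\na u+\na p=0,\qquad \dv u=0 .
\]
Then, with $\bar p=\int p\,\zeta$,
\begin{align}
\|p-\bar p\|_{L^{3/2}(G)}&\le C_G\big(\|u\|_{L^3(G)}^2+\kappa\|\na u\|_{L^2(G)}\big),\label{P1}\\
\|p-\bar p\|_{W^{2,1}(G)}&\le C_{G,G'}\big(\|u\|_{H^1(G')}^2+\kappa\|\na u\|_{L^2(G')}\big).\label{P2}
\end{align}
\end{lemma}

\begin{proof}
Since $\na p=\dv(\kappa\na u-u\otimes u)$, estimate \eqref{P1} is Ne\v cas' inequality. It also holds with $G'$ in place of $G$.

Cover $\overline G$ by finitely many balls $B$ with $2B\Subset G'$. For each of them, extend $u|_{2B}$ to a compactly supported, divergence-free field $\tilde u$ with $\|\tilde u\|_{H^1(\R^3)}\le C\|u\|_{H^1(G')}$. By \cite{CLMS}, the function $\sum_{i,k}\p_i\tilde u_k\p_k\tilde u_i$ belongs to the Hardy space $\mathcal H^1(\R^3)$, with norm at most $C\|\na\tilde u\|_{L^2}^2$. Its Newtonian potential $p_1$ therefore satisfies
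\[
\|\na^2p_1\|_{L^1}+\|\na p_1\|_{L^{3/2}}+\|p_1\|_{L^3}\le C\|\na\tilde u\|_{L^2}^2 .
\]
The function $p-\bar p-p_1$ is harmonic in $2B$. Its $C^2(B)$ norm is thus bounded by its $L^{3/2}(2B)$ norm, and \eqref{P2} follows from \eqref{P1} on $G'$.
\end{proof}

The mean values $\pi_j=\int p^j\zeta$ can be estimated without using $\na u$.

\begin{lemma}\label{Lmean}
For every $j\in\I$, we have $|\pi_j|\le C(1+\alpha_j)+C_0$.
\end{lemma}

\begin{proof}
Let $j,j+1\in\I$. The function $g(x)=\zeta(x)-\frac18\zeta(x/2)$ is radial and has zero integral. Hence $g=\dv X$ for a smooth radial field $X$ with compact support in $\{1<|x|<4\}$. Testing \eqref{NS} with $X$ gives
\[
\big|\pi_j-\tfrac14\pi_{j+1}\big|=\Big|\int p^j\dv X\Big|
=\Big|\int u^j\otimes u^j:\na X+u^j\cdot\Delta X\Big|\le C(1+a_j+a_{j+1}).
\]
We iterate this and use $a_{j+k}\le\Lambda^k\alpha_j$ with $\Lambda<4$. For every $n\ge0$ with $j+n\in\I$,
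\[
|\pi_j|\le C(1+\alpha_j)+4^{-n}|\pi_{j+n}| .
\]
In cases (E) and (W) the last term tends to zero as $n\to\infty$, because $p\to0$ at infinity. In case (I) we take $j+n=-1$.
\end{proof}

\section{A one-sided energy estimate}\label{Sec4}

In the next estimate, the inflow $(u_\rho)_-=\max\{-u_\rho,0\}$ is never multiplied by the unknown function $\Phi$.

\begin{lemma}\label{Lenergy}
Let $r_1<r_2<r_3$ be radii of spheres contained in $\Omega$. Suppose that $p>-T$ on $S_{r_2}$ for some $T>0$. Then
\begin{equation}\label{onesided}
\int_{r_2<|x|<r_3}|\omega|^2\dd x\le\int_{S_{r_1}\cup S_{r_3}}\big((u_\rho)_+|\Phi|+|\na\Phi|\big)\dd S+T\int_{S_{r_1}}(u_\rho)_-\dd S .
\end{equation}
\end{lemma}

\begin{proof}
For a smooth function $\Psi$, set $\mathcal F_r[\Psi]=\int_{S_r}(\Psi u_\rho-\p_\rho\Psi)\dd S$. Then
\begin{equation}\label{flux}
\mathcal F_{r'}[\Psi]-\mathcal F_r[\Psi]=\int_{r<|x|<r'}\mathcal L\Psi\dd x .
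\end{equation}
If $H$ is smooth, convex and nondecreasing, then \eqref{head} gives
\[
\mathcal L\,H(\Phi)=-H'(\Phi)|\omega|^2-H''(\Phi)|\na\Phi|^2\le0 .
\]
Take $c>0$ so small that $\Phi>-T+c$ on $S_{r_2}$. Let $H_1$ and $H_2$ be the convolutions of $(t-2c)_+$ and of $\max\{t,-T\}$ with an even mollifier supported in $[-c,c]$. Both functions are convex, and their derivatives take values in $[0,1]$.

We have $H_1(t)=0$ for $t\le c$. By \eqref{end}, $H_1(\Phi)$ vanishes near the outer end of $\Omega$. Hence \eqref{flux} gives
\begin{equation}\label{goodflux}
\mathcal F_{r_3}[H_1(\Phi)]\ge0 .
\end{equation}

We have $H_2(t)=t$ for $t\ge-T+c$. So the function $\Psi$ that equals $H_2(\Phi)$ for $|x|\le r_2$ and $\Phi$ for $|x|\ge r_2$ is smooth. It satisfies $\mathcal L\Psi\le0$ inside $S_{r_2}$ and $\mathcal L\Psi=-|\omega|^2$ outside. By \eqref{flux} and \eqref{goodflux},
\[
\int_{r_2<|x|<r_3}|\omega|^2\le\mathcal F_{r_1}[H_2(\Phi)]-\mathcal F_{r_3}[\Phi]
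\le\mathcal F_{r_1}[H_2(\Phi)]+\mathcal F_{r_3}[H_1(\Phi)-\Phi].
\]
The gradients of $H_2(\Phi)$ and of $H_1(\Phi)-\Phi$ are bounded by $|\na\Phi|$. As $c\to0$, these two functions converge uniformly to $\max\{\Phi,-T\}$ and to $\Phi_-$. Finally,
\[
\max\{\Phi,-T\}\,u_\rho\le(u_\rho)_+|\Phi|+T(u_\rho)_-,\qquad \Phi_-u_\rho\le(u_\rho)_+|\Phi| .
\]
This proves \eqref{onesided}.
\end{proof}

\section{A reverse Hardy inequality}\label{Sec5}

\begin{prop}\label{Phardy}
For every $j\in\Z$,
\begin{equation}\label{RH}
e_j\le C(1+\alpha_j)+C_0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\delta=2^{-J}$, where the integer $J\ge4$ will be chosen in terms of $M,s,L,\Lambda$. Call $j$ admissible if $j+k\in\I$ for all $|k|\le J+2$, and if the net flux $2^{-j}m$ of $u^j$ is at least $-\delta$. All but finitely many $j\in\I$ are admissible. In case (W) every $j$ is admissible.

Fix an admissible $j$. In Steps 1--3 we write $u,p,\Phi$ for the quantities rescaled to level $j$, and we put
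\[
E=E_j,\qquad Y=1+\alpha_j+|\pi_j| .
\]

\textbf{Step 1. The middle sphere.}
Apply \eqref{P2} with $G=\{\frac14<|x|<2\}$ and $G'=\{\frac18<|x|<4\}$. By \eqref{scale}, $\|p\|_{W^{2,1}(G)}\le C(E+Y)$, with $C$ independent of $\delta$. Since $W^{2,1}(\Sp)$ embeds in $C(\Sp)$, Fubini's theorem gives $r_2\in(\frac14,\frac12)$ such that
\begin{equation}\label{T}
|p|<T:=C(E+Y)\qquad\text{on }S_{r_2}.
\end{equation}

\textbf{Step 2. The end spheres.}
Let $s'=s/(s-1)$ and
\[
h(r)=\|\Phi\|_{L^{s'}(S_r)}+\|\na\Phi\|_{L^1(S_r)} .
\]
We claim that for every $\eta>0$,
\begin{equation}\label{hsmall}
\int_\delta^8h(r)\dd r\le\eta E+C_{\delta,\eta}Y .
\end{equation}
Let $G=\{\delta<|x|<8\}$ and $G'=\{\delta/2<|x|<16\}$. By \eqref{scale},
\[
\|\na u\|_{L^2(G')}^2\le C_\delta E,\qquad \|u\|_{L^2(G')}^2\le C_\delta Y .
\]
The embeddings $H^1(\Sp)\subset L^{2s'}(\Sp)$, $W^{2,1}(\Sp)\subset L^{s'}(\Sp)$ and $W^{2,1}(G)\subset W^{1,1}(G)$ are compact. So for $\eta_1>0$ and $\delta\le r\le8$,
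\begin{align*}
\|u\|_{L^{2s'}(S_r)}^2&\le\eta_1\|\na u\|_{L^2(S_r)}^2+C_{\delta,\eta_1}\|u\|_{L^2(S_r)}^2,\\
\|p\|_{L^{s'}(S_r)}&\le\eta_1\|p\|_{W^{2,1}(S_r)}+C_{\delta,\eta_1}\|p\|_{L^1(S_r)},\\
\|\na p\|_{L^1(G)}&\le\eta_1\|p\|_{W^{2,1}(G)}+C_{\delta,\eta_1}\|p\|_{L^1(G)} .
\end{align*}
Also $|u||\na u|\le\eta_1|\na u|^2+C_{\eta_1}|u|^2$. Integrating in $r$ and using \eqref{P2}, we find
\[
\int_\delta^8h\dd r\le C_\delta\eta_1(E+Y)+C_{\delta,\eta_1}\big(Y+\|p\|_{L^1(G)}\big).
\]
By \eqref{P1} and interpolation of $L^3$ between $L^2$ and $H^1$, we have $\|p\|_{L^1(G)}\le\eta_2E+C_{\delta,\eta_2}Y$ for every $\eta_2>0$. Choosing first $\eta_1$ and then $\eta_2$ proves \eqref{hsmall}.

By Chebyshev's inequality and the bound $\Out\le M$, there are $r_1\in(\delta,2\delta)$ and $r_3\in(4,8)$ such that, for $i=1,3$,
\begin{equation}\label{ends}
\int_{S_{r_i}}(x\cdot u)_+^s\dd S\le3M^sr_i^2,\qquad h(r_i)\le\frac3\delta\int_\delta^8h\dd r .
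\end{equation}
H\"older's inequality gives $\int_{S_{r_1}}(u_\rho)_+\dd S\le CM\delta$. Since the net flux is at least $-\delta$,
\begin{equation}\label{inflow}
\int_{S_{r_1}}(u_\rho)_-\dd S\le C\delta ,
\end{equation}
with $C$ independent of $\delta$.

\textbf{Step 3. Absorption.}
Lemma \ref{Lenergy} is invariant under scaling. Inserting \eqref{T}--\eqref{inflow} into it yields
\[
\int_{1/2<|x|<4}|\omega|^2\le C\delta(E+Y)+C_\delta\big(\eta E+C_{\delta,\eta}Y\big).
\]
Since $\dv u=0$, a cut-off argument gives $e_j\le C\int_{1/2<|x|<4}(|\omega|^2+|u|^2)$. We now fix $\delta$ small and then $\eta$ small, so that $e_j\le\frac12E_j+CY$. By Lemma \ref{Lmean},
\begin{equation}\label{half}
e_j\le\tfrac12E_j+C(1+\alpha_j)+C_0 .
\end{equation}
After enlarging $C_0$ to cover the finitely many non-admissible indices in $\I$, this holds for all $j\in\Z$.

\textbf{Step 4. Conclusion.}
Apply \eqref{half} at the index $j+k$ and divide by $L^{|k|}$. By \eqref{slow},
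\[
L^{-|k|}e_{j+k}\le\tfrac12E_j+C(1+\alpha_j)+C_0 .
\]
Take the supremum over $k$. Since $e_j\le E_j<\infty$, estimate \eqref{RH} follows.
\end{proof}

\section{Euler flows tangent to spheres}\label{Sec6}

\subsection{Steady flows on one sphere}
In this subsection, $\na$ and $\dv$ are the tangential operators on $\Sp\subset\R^3$. We regard tangent fields as $\R^3$-valued functions. The steady Euler equations on $\Sp$ then read
\begin{equation}\label{ES}
(V\cdot\na)V+\na P=-|V|^2\xi,\qquad \dv V=0,\qquad \xi\in\Sp .
\end{equation}

\begin{lemma}\label{Lcont}
Let a tangent field $V\in H^1(\Sp)$ and a function $P\in W^{2,1}(\Sp)$ solve \eqref{ES}. Then $V$ has a continuous representative, and
\begin{equation}\label{supV}
\|V\|_{L^\infty}^2\le C\big(\|V\|_{H^1}^2+\|\na P\|_{W^{1,1}}\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\xi_0\in\Sp$ and $0<r\le1/80$. Let $B_r=\{\xi\in\Sp:|\xi-\xi_0|<r\}$, let $\bar V$ be the mean of $V$ over $B_{2r}$, and put
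\[
\mathcal E=\mathcal E(r)=\int_{B_{2r}}\Big(|\na V|^2+|\na^2P|+\frac{|\na P|}r\Big).
\]
Since $\na P\in L^2(\Sp)$, we have $\mathcal E(r)\to0$ as $r\to0$.

\textbf{Step 1. Trajectories.}
The normalized area measure is a stationary solution of the continuity equation with velocity $V$. Fix $\tau>0$. By the superposition principle \cite[Theorem 8.2.1]{AGS}, there is a probability measure on absolutely continuous curves $X:[0,\tau]\to\Sp$ such that $\dot X=V(X)$ for almost every time, and $X(t)$ is uniformly distributed for each $t$.

Approximate $V$ in $H^1$ by smooth functions $V_k$. Then $(V\cdot\na)V_k\to(V\cdot\na)V$ in $L^1(\Sp)$, so we can pass to the limit in the chain rule along almost every curve. It follows that $\dot X$ has an absolutely continuous representative with
\begin{equation}\label{ode}
\dot X(0)=V(X(0)),\qquad \ddot X=-\na P(X)-|\dot X|^2X .
\end{equation}

Write $c=|V(X(0))|$ and suppose $c>0$. Call an initial arc $\gamma$ of $X$ \emph{straight} if it lies in $\overline{B_r}$ and $|\dot X-\dot X(0)|\le c/5$ on it. On a straight arc, the length between two points is at most $3/2$ times their distance. So its length in any ball of radius $\varrho$ is at most $3\varrho$.

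The trace inequality for measures of linear growth \cite[Section 1.4]{Maz} states that $\int|f|\dd\mu\le CK\|\na f\|_{L^1}$ for $f\in C_c^\infty(\R^2)$, if $\mu$ gives mass at most $K\varrho$ to each disk of radius $\varrho$. Using a chart and a cut-off, we obtain for every straight arc and every smooth $f$
\[
\int_\gamma|f|\dd l\le C\int_{B_{2r}}\Big(|\na f|+\frac{|f|}r\Big).
\]
For almost every curve, this extends to $f=\na P$ and to $f=V-\bar V$. Indeed, if smooth $f_k$ converge to $f$ in $W^{1,1}\cap L^2$, then the expectation of $\int_0^\tau|f_k-f|(X)|\dot X|\dd t$ is a constant times $\int_{\Sp}|f_k-f||V|$, which tends to zero. Together with Poincar\'e's inequality, this gives
\begin{equation}\label{trace}
\int_\gamma|\na P|\dd l\le C_1\mathcal E,\qquad \int_\gamma|V-\bar V|\dd l\le C_1r\mathcal E^{1/2}.
\end{equation}

\textbf{Step 2. Fast trajectories cross the cap.}
By \eqref{ode} and \eqref{trace}, on a straight arc we have
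\begin{equation}\label{turn}
|\dot X-\dot X(0)|\le\frac5{4c}\int_\gamma|\na P|\dd l+\frac{6c}5\cdot3r\le\frac{2C_1\mathcal E}c+4cr .
\end{equation}
Suppose that $X(0)\in B_{r/2}$, $c^2\ge40C_1\mathcal E$ and $c\tau\ge4r$. Then the right side of \eqref{turn} is at most $c/10$. By continuity of $\dot X$, the curve stays straight until it reaches $\p B_r$, and it does so before time $\tau$. This arc has length at least $r/2$. Averaging over it and using \eqref{trace} and \eqref{turn}, we get
\[
|V(X(0))-\bar V|\le C\mathcal E^{1/2}+4cr .
\]
Since $\tau$ is arbitrary, we conclude that
\begin{equation}\label{alt}
\min\big\{|V|,\ |V-\bar V|\big\}\le C\mathcal E(r)^{1/2}+4r|V|\qquad\text{a.e. in }B_{r/2}.
\end{equation}

\textbf{Step 3. Boundedness and continuity.}
Taking $r=1/80$ in \eqref{alt} proves \eqref{supV}. Hence the right side of \eqref{alt} is bounded by a number $\sigma=\sigma(r)>0$ that tends to zero with $r$.

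If $|\bar V|\le3\sigma$, then $|V|\le4\sigma$ almost everywhere in $B_{r/2}$. Otherwise the function $|V|\in H^1(B_{r/2})$ omits the interval $(\sigma,2\sigma)$. Since $B_{r/2}$ is connected, either $|V|\le\sigma$ almost everywhere in it, or $|V-\bar V|\le\sigma$ almost everywhere in it. In every case, the essential oscillation of $V$ on $B_{r/2}$ is at most $8\sigma$. As $\xi_0$ was arbitrary, $V$ has a continuous representative.
\end{proof}

\begin{lemma}\label{Lmin}
Under the assumptions of Lemma \ref{Lcont}, $V$ vanishes at every point where $P$ attains its minimum.
\end{lemma}

\begin{proof}
Suppose that $P$ is minimal at $\xi_0$ and $V(\xi_0)\ne0$. On a small cap $B$ around $\xi_0$, the function $|V|$ is bounded below and $n=V/|V|$ belongs to $H^1\cap C$. Let $D$ be the covariant derivative on $\Sp$. The tangential part of \eqref{ES} is $D_VV=-\na P$. Together with $\dv V=0$, it gives
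\[
-|V|^{-2}\na P=D_nn-n\dv n=:Z(n).
\]

Choose spherical coordinates whose poles lie outside $\overline B$. A direct computation gives $Z(e_\theta)=-\cot\phi\,e_\phi$, so $\dv Z(e_\theta)=1$. After shrinking $B$, the field $n$ is the rotation of $e_\theta$ by an angle $\vartheta\in H^1(B)$. Then $Z(n)=Z(e_\theta)+\na^\perp\vartheta$, and the last term is divergence free. Therefore
\begin{equation}\label{gauss}
-\dv\big(|V|^{-2}\na P\big)=1\qquad\text{weakly in }B .
\end{equation}
This equation is uniformly elliptic, and $P\in H^1\cap C$. By the strong maximum principle for weak supersolutions \cite[Theorem 8.19]{GT}, $P$ is constant in $B$. This contradicts \eqref{gauss}.
\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{Peuler}
Let $v\in H^1_{\rm loc}(\R^3\setminus\{0\})$ and $q\in L^{3/2}_{\rm loc}(\R^3\setminus\{0\})$ satisfy
\[
v\cdot\na v+\na q=0,\qquad \dv v=0,\qquad x\cdot v=0 .
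\]
Suppose that
\begin{equation}\label{decay}
\lim_{R\to\infty}\frac1R\int_{R<|x|<2R}\Big(|\na v|^2+\frac{|v|^2}{|x|^2}\Big)\dd x=0 .
\end{equation}
Then $v=0$.
\end{prop}

\begin{proof}
By \eqref{P2} with $\kappa=0$, we have $q\in W^{2,1}_{\rm loc}$, so the equations hold almost everywhere. Put $V_\rho(\xi)=v(\rho\xi)$ and $P_\rho(\xi)=q(\rho\xi)$. For $\rho$ in a set $\mathcal G$ of full measure, the pair $(V_\rho,P_\rho)$ satisfies the assumptions of Lemma \ref{Lcont}, and we use its continuous representative. The radial component of the Euler equations is $\rho\,\p_\rho q=|v|^2$. After removing a null set from $\mathcal G$, we thus have for $\rho<\rho'$ in $\mathcal G$
\begin{equation}\label{radial}
P_{\rho'}-P_\rho=\int_\rho^{\rho'}|V_t|^2\,\frac{\dd t}t\qquad\text{a.e. on }\Sp .
\end{equation}

Fix a countable base of open caps $B$, and add $\Sp$ itself to this family. Let $\sigma_B(\rho)=\sup_B|V_\rho|^2$. By \eqref{supV} and Fubini's theorem, each $\sigma_B$ is locally integrable on $(0,\infty)$. By \eqref{radial} and the continuity of $P_\rho$ and $P_{\rho'}$,
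\begin{equation}\label{incr}
0\le P_{\rho'}-P_\rho\le\int_\rho^{\rho'}\sigma_B(t)\,\frac{\dd t}t\qquad\text{everywhere on }B .
\end{equation}
Taking $B=\Sp$, we see that $\mu(\rho)=\min_{\Sp}P_\rho$ extends from $\mathcal G$ to a nondecreasing, locally absolutely continuous function.

Let $\rho\in\mathcal G$ be a point of differentiability of $\mu$ and a Lebesgue point of every $\sigma_B$. Let $P_\rho$ attain its minimum at $\xi$. For each cap $B\ni\xi$ in the base, \eqref{incr} gives
\[
\mu(\rho')-\mu(\rho)\le P_{\rho'}(\xi)-P_\rho(\xi)\le\int_\rho^{\rho'}\sigma_B(t)\,\frac{\dd t}t ,
\]
so $\mu'(\rho)\le\sigma_B(\rho)/\rho$. We shrink $B$ to $\xi$ and use Lemmas \ref{Lcont} and \ref{Lmin} to get $\mu'(\rho)=0$. Hence $\mu$ is constant.

Finally, apply \eqref{P2} with $\kappa=0$ to $(v(R\,\cdot),q(R\,\cdot))$. By \eqref{decay} and the embedding $W^{2,1}(\Sp)\subset C(\Sp)$, there are radii $\rho_k\in\mathcal G$ with $\rho_k\to\infty$ and $\osc P_{\rho_k}\to0$. For $\rho\in\mathcal G$ and large $k$,
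\[
0\le P_\rho-\mu\le P_{\rho_k}-\mu\le\osc P_{\rho_k}.
\]
Thus $q$ is constant, and $|v|^2=\rho\,\p_\rho q=0$.
\end{proof}

\section{Proof of Theorems \ref{Thm1} and \ref{Thm2}}\label{Sec7}

The ``only if'' parts are obvious. The ``if'' parts are contained in the following proposition.

\begin{prop}\label{Pbound}
In each of the cases \textup{(E)}, \textup{(I)} and \textup{(W)}, we have $\sup_\Omega|x||u(x)|<\infty$. In case \textup{(W)}, this supremum is bounded in terms of $M$ and $s$ only.
\end{prop}

\begin{proof}
It suffices to bound $\sup_ja_j$. Indeed, Proposition \ref{Phardy} then bounds $\sup_je_j$, and (R) gives the pointwise estimate.

Suppose that $a_{j_n}\to\infty$ along some sequence. In case (W) we allow the solution to depend on $n$, with $M$ and $s$ fixed. This is legitimate because $\Lambda=2$, $L=4$ and $C_0=0$ in that case.

\textbf{Step 1. Choice of scales.}
Choose $k_n$ with $a_{j_n+k_n}\ge\frac12w(k_n)\alpha_{j_n}$. Put $i_n=j_n+k_n$ and $\lambda_n^2=a_{i_n}$. Then $\lambda_n^2\ge\frac12a_{j_n}\to\infty$, and \eqref{slow} gives
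\[
\alpha_{i_n}\le w(k_n)\alpha_{j_n}\le2\lambda_n^2 .
\]
By \eqref{slow} and Proposition \ref{Phardy}, for all large $n$ and all $k\in\Z$,
\begin{equation}\label{peak}
a_{i_n+k}+e_{i_n+k}\le Cw(k)\lambda_n^2 .
\end{equation}
In cases (E) and (I) we must have $|i_n|\to\infty$. So in every case the domains of $u^{i_n}$ exhaust $\R^3\setminus\{0\}$, and the net fluxes $2^{-i_n}m$ tend to zero.

\textbf{Step 2. Passage to the limit.}
Define
\[
v_n=\frac{u^{i_n}}{\lambda_n},\qquad q_n=\frac{p^{i_n}-\pi_{i_n}}{\lambda_n^2}.
\]
This pair solves the steady Navier--Stokes equations with viscosity $1/\lambda_n$. By \eqref{peak}, \eqref{scale} and \eqref{P1}, it is bounded in $H^1_{\rm loc}\times L^{3/2}_{\rm loc}$. Along a subsequence, it converges weakly to a pair $(v,q)$, and $v_n\to v$ strongly in $L^2_{\rm loc}$. Hence $(v,q)$ is a steady Euler flow in $\R^3\setminus\{0\}$, and
\begin{equation}\label{nonzero}
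\int_A|v|^2=1 .
\end{equation}

On each fixed annulus, $(x\cdot u^{i_n})_+$ is bounded in $L^1$, because $\Out\le M$. Since the net fluxes are bounded, $(x\cdot u^{i_n})_-$ is bounded in $L^1$ as well. Dividing by $\lambda_n$ gives $x\cdot v=0$.

Finally, \eqref{peak} and \eqref{scale} give, for $k\ge0$,
\[
2^{-k}\int_{2^kA}\Big(|\na v|^2+\frac{|v|^2}{|x|^2}\Big)\dd x\le C\Big(\frac\Lambda4\Big)^k .
\]
As $\Lambda<4$, condition \eqref{decay} holds. Proposition \ref{Peuler} yields $v=0$, which contradicts \eqref{nonzero}.
\end{proof}

\section{Proof of Theorem \ref{Thm3}}\label{Sec8}

We first treat solutions with no radial velocity.

\begin{lemma}\label{Ltang}
Let $u$ solve \eqref{NS} in $\R^3\setminus\{0\}$ and satisfy \eqref{crit}. If $x\cdot u\equiv0$, then $u\equiv0$.
\end{lemma}

\begin{proof}
Let $y(\rho)=\int_{\Sp}|u(\rho\xi)|^2\dd\xi$. We integrate the identity $\frac12\Delta|u|^2=|\na u|^2+\dv(\Phi u)$ over a sphere. The last term contributes nothing because $u_\rho=0$. Hence
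\[
y''+\frac2\rho y'=2\int_{\Sp}|\na u|^2(\rho\xi)\dd\xi .
\]
The restriction of $u$ to each sphere is tangent and divergence free. Testing it against the tangential gradients of the coordinate functions shows that its Cartesian components have mean zero. By Poincar\'e's inequality on $\Sp$, the right side above is at least $4y/\rho^2$.

Thus $Y(t)=e^{2t}y(e^t)\ge0$ satisfies $Y''-3Y'\ge2Y$ on $\R$, and $Y$ and $Y'$ are bounded. The function $\chi(t)=1/\cosh(t/4)$ satisfies $|\chi'|\le\chi/4$ and $|\chi''|\le\chi/16$. Therefore
\[
2\int Y\chi\le\int Y(\chi''+3\chi')\le\frac{13}{16}\int Y\chi ,
\]
and so $Y\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
By Theorems \ref{Thm1} and \ref{Thm2}, the solution satisfies \eqref{crit} with some constant. It therefore falls under case (W), and part (i) follows from Proposition \ref{Pbound}.

For part (ii), we use the theorem of Miura and Tsai \cite{MT}: there is $\varepsilon_*>0$ such that every solution of \eqref{NS} in $\R^3\setminus\{0\}$ with $|u|\le\varepsilon_*/|x|$ is a Landau solution.

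If (ii) fails, there are solutions $u_n$ that are not Landau solutions and whose outflows are bounded by numbers $M_n\to0$. After rescaling, we may assume that $\max_{S_1}|u_n|\ge\varepsilon_*$. By part (i), $|x||u_n|$ is bounded uniformly in $n$. By (R), a subsequence converges smoothly on compact subsets of $\R^3\setminus\{0\}$ to a nonzero solution $u$ satisfying \eqref{crit}. The limit has $x\cdot u\le0$ and zero net flux, so $x\cdot u\equiv0$. This contradicts Lemma \ref{Ltang}.

The last assertion of the theorem follows by taking $s=2$.
\end{proof}

\section{Proof of Corollary \ref{Cor}}\label{Sec9}

In all three parts, Theorem \ref{Thm1} or Theorem \ref{Thm2} gives \eqref{crit}. By (R), we also have $|\na u|\le C|x|^{-2}$ and $|\na p|\le C|x|^{-3}$.

For (i), integrating $\na p$ from infinity gives $|p|\le C|x|^{-2}$. Hence the flux of $\frac12\na|u|^2-\Phi u$ through $S_R$ is $O(1/R)$. The divergence of this field is $|\na u|^2$, so the energy equality follows on letting $R\to\infty$. For a solution in all of $\R^3$, the same computation gives $\int_{\R^3}|\na u|^2=0$, and therefore $u\equiv0$.

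For (ii) and (iii), let $R_n\to\infty$ or $R_n\to0$, respectively. A subsequence of $R_nu(R_n\,\cdot)$ converges smoothly on compact subsets of $\R^3\setminus\{0\}$, and so do the rescaled pressure gradients. The limit satisfies \eqref{crit}, and its outflow is at most $\varepsilon$ at every scale. By Theorem \ref{Thm3} it is a Landau solution.

The force $b$ is invariant under scaling and does not change when a constant is added to the pressure. So the limit is $U^b$, whichever subsequence is taken. Thus $Ru(R\,\cdot)\to U^b$ uniformly on $S_1$, which is the stated expansion.

If $b=0$ in (iii), then $u=o(|x|^{-1})$ at the origin. By the theorem of Kim and Kozono \cite{KK}, a smooth solution in a punctured ball with this behavior extends smoothly across the origin. \qed

\end{document}
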